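\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Cs}{\ensuremath{\mathrm{C}^\ast}}
\newcommand{\Otwo}{\mathcal{O}_2}
\newcommand{\Oinf}{\mathcal{O}_\infty}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Vf}{\mathcal{V}_{\mathrm{full}}}
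\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ind}{ind}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,noitemsep}

\begin{document}

\title[Classification of amenable actions on $\Oinf$-stable \Cs-algebras]{Amenable actions on $\Oinf$-stable \Cs-algebras are classified by ideal-related Kasparov theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a second-countable, locally compact group. We prove that amenable, isometrically shift-absorbing, equivariantly $\Oinf$-stable $G$-actions on separable, nuclear, stable \Cs-algebras are classified up to cocycle conjugacy by the induced action on the primitive ideal space together with ideal-related equivariant $KK$-theory. No restriction is placed on the ideal structure, and there is a unital version. We also determine the range of the invariant. As an application, such actions of a simply connected solvable Lie group on a given algebra are determined by the induced action on its primitive ideal space.
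\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
\renewcommand\thetheorem{\Alph{theorem}}

This article addresses the following question: which data, besides the induced action on the primitive ideal space, determine a group action on a non-simple, purely infinite \Cs-algebra?
Throughout, $G$ is a second-countable, locally compact group. The actions to be classified are amenable and isometrically shift-absorbing, the two hypotheses isolated by Gabe and Szab\'o \cite{GS24} (see Definition \ref{def:amenable}).

If such an action $\alpha$ on a separable, nuclear, stable \Cs-algebra $A$ absorbs the trivial action on $\Otwo$, no further data is needed. Pagliero and Szab\'o \cite{PS25} proved that $\alpha$ is then determined by the induced action $\alpha^\sharp$ on $\Prim(A)$, and Pagliero \cite{Pag24} showed that every continuous action on $\Prim(A)$ occurs. Absorbing $\Otwo$ erases all $K$-theory, so these results describe a single action for each $G$-space. Here we classify all the others.

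Let $G$ act by homeomorphisms on a topological space $X$. An \emph{$X$-algebra} is a separable \Cs-algebra $A$ with an action $\alpha$ of $G$ and an order preserving map $U\mapsto A(U)$ from the open subsets of $X$ to the ideals of $A$, such that $\alpha_g(A(U))=A(gU)$. It is \emph{continuous} if this map preserves arbitrary suprema and infima, and \emph{tight} if the map is an order isomorphism. Every action is tight over its own primitive ideal space. The group $KK^G(X;A,B)$ is defined like $KK^G(A,B)$, using only bimodules that respect the distinguished ideals (Definition \ref{def:kk}).

\begin{theorem}\label{thm:main}
Let $A$ and $B$ be nuclear, tight $X$-algebras whose actions are amenable, isometrically shift-absorbing and equivariantly $\Oinf$-stable. Let $x\in KK^G(X;A,B)$ be invertible.
\begin{enumerate}
\item If $A$ and $B$ are stable, then $x$ is the class of a cocycle conjugacy over $X$.
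\item If $A$ and $B$ are unital, then $x$ is the class of a cocycle conjugacy over $X$ if and only if it maps $[1_A]_0$ to $[1_B]_0$.
\end{enumerate}
\end{theorem}

\begin{definition}
A \emph{cocycle conjugacy} between actions $\alpha:G\curvearrowright A$ and $\beta:G\curvearrowright B$ consists of an isomorphism $\f:A\to B$ and a strictly continuous unitary $\beta$-cocycle $c$ in $\M(B)$ with $\f\circ\alpha_g=\Ad(c_g)\circ\beta_g\circ\f$. It is \emph{over $X$} if $\f(A(U))=B(U)$ for all $U$. An action $\alpha$ is \emph{equivariantly $\Oinf$-stable} if it is cocycle conjugate to $\alpha\otimes\id_{\Oinf}$.
\end{definition}

If $G$ is non-trivial, equivariant $\Oinf$-stability follows from the other two hypotheses \cite[Section 3]{GS24}. For trivial $G$, Theorem \ref{thm:main} is Kirchberg's classification of nuclear $\Oinf$-stable \Cs-algebras \cite{Kir00}, for which Gabe gave a complete proof in \cite{Gab24}. When $X$ is a point, it is the dynamical Kirchberg--Phillips theorem \cite{GS24}. Apart from these two cases and the $\Otwo$-stable one, the closest earlier result known to us is Szab\'o's classification of Rokhlin flows \cite[Theorem B]{Sza21b}.

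We also find the range of the invariant. The bijection obtained in \cite{Pag24} accounts for the zero class on the right-hand side below.

\begin{theorem}\label{thm:range}
Let $X$ be the primitive ideal space of a separable, nuclear \Cs-algebra, equipped with a continuous action of $G$. Then the natural map
\[
\frac{\begin{Bmatrix}\textup{amenable, isometrically shift-absorbing,}\\ \textup{equivariantly $\Oinf$-stable actions on}\\ \textup{stable, nuclear, tight $X$-algebras}\end{Bmatrix}}{\textup{cocycle conjugacy over $X$}}
\longrightarrow
\frac{\begin{Bmatrix}\textup{amenable actions on}\\ \textup{nuclear, continuous}\\ \textup{$X$-algebras}\end{Bmatrix}}{KK^G(X)\textup{-equivalence}}
\]
is a bijection.
\end{theorem}

For some groups the $KK$-theoretic part of the invariant carries no dynamical information.

\begin{corollary}\label{cor:lie}
Let $G$ be a connected, amenable Lie group with maximal compact subgroup $L$. Let $\alpha$ and $\beta$ be isometrically shift-absorbing, equivariantly $\Oinf$-stable actions on a separable, nuclear, stable \Cs-algebra $A$. If $\alpha^\sharp=\beta^\sharp$ and $\alpha|_L=\beta|_L$, then $\alpha$ and $\beta$ are cocycle conjugate.
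\end{corollary}

The condition on $L$ is void when $G$ is simply connected and solvable. For actions of $\mathbb{R}^k$ on $\Oinf$-stable algebras, isometric shift-absorption is the Rokhlin property \cite{GS24}. Thus, for stable algebras, the corollary extends Szab\'o's theorem from flows to $\mathbb{R}^k$ for every $k$.

As in the work of Kirchberg, Phillips and Gabe, an $\Otwo$-stable embedding serves as a base point, and we take it from \cite{PS25}. The dynamical hypotheses are then used through the reduction principle of Gabe and Szab\'o (Lemma \ref{lem:containment}). From there, the proofs in \cite{Gab24,GS24} go through a stable uniqueness theorem \cite{GS22}, which we do not need. Its replacement is Theorem \ref{thm:embedding}: every bimodule that respects the ideals is a submodule, usually not complemented, of one on which $A$ acts by compact operators. This was suggested by the way Gabe compresses $\Otwo\otimes\K$ into a corner in \cite[Section 7]{Gab24}. It converts Kasparov cycles into homomorphisms, and homotopies of cycles into homotopies of homomorphisms. Uniqueness then follows from homotopy invariance, as in Phillips' approach \cite{Phi00} (see \cite[Section 4]{Sza21b} for an ideal-preserving version).

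Section 1 sets up $KK^G(X)$ and its Cuntz picture. Section 2 proves the embedding theorem, and Section 3 studies the group of full homomorphisms. In Section 4 we identify this group with $KK^G(X;A,B)$ and deduce Theorem \ref{thm:main}. Section 5 contains the proofs of Theorem \ref{thm:range} and Corollary \ref{cor:lie}.

\renewcommand\thetheorem{\arabic{section}.\arabic{theorem}}

\section{Ideal-related equivariant Kasparov theory}

The constructions in this section are standard when $X$ is a point or $G$ is trivial. We record the versions that are needed later.

\begin{notation}
The actions on $A$ and $B$ are denoted by $\alpha$ and $\beta$. If $B$ is an $X$-algebra and $D$ is a separable \Cs-algebra with a $G$-action, the minimal tensor product $B\otimes D$ is an $X$-algebra with ideals $B(U)\otimes D$. We write $IB=C([0,1],B)$. The algebras $\Otwo$, $\Oinf$, $\K$ and $C[0,1]$ carry the trivial action unless stated otherwise. We set $\Hil_G=L^2(G)$ and $\Hil=\ell^2\otimes\Hil_G$, with the left regular representation $\lambda$ and its multiple $\lambda^\infty$.

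A \emph{$G$-module} over $B$ is a countably generated Hilbert $B$-module with a compatible continuous action of $G$. For an adjointable operator $T$ between $G$-modules, put $g\cdot T=gTg^{-1}$. This is norm-continuous in $g$ if $T$ is compact.

Limits in the presence of a variable $g\in G$ are understood to be uniform on compact sets. By \cite[Lemma 1.4]{Kas88}, every separable \Cs-algebra with a $G$-action has an increasing approximate unit of positive contractions that is asymptotically invariant, and quasicentral for any given separable set of multipliers.
\end{notation}

\begin{definition}
Let $A$ and $B$ be $X$-algebras. An \emph{$X$-correspondence} from $A$ to $B$ is a $G$-module $\E$ over $B$ with an equivariant, possibly degenerate, $\ast$-homomorphism $\f:A\to\LL(\E)$ such that
\begin{equation}\label{eq:X}
\ip{\E}{\f(A(U))\E}\subseteq B(U)\quad\text{for all open }U\subseteq X.
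\end{equation}
Its \emph{essential part} is $\overline{\f(A)\E}$. It is \emph{proper} if $\f(A)\subseteq\K(\E)$, and then so is its essential part. It is \emph{$X$-full} if for every ideal $J$ of $A$ there is $U$ such that $J\subseteq A(U)$ and $B(U)$ is contained in the closed span of $\ip{\E}{\f(J)\E}$.

An \emph{$X$-homomorphism} is an equivariant $\ast$-homomorphism $\f:A\to B$ with $\f(A(U))\subseteq B(U)$ for all $U$. It turns $B$ into a proper $X$-correspondence $B_\f$, and we apply the terms above to $\f$ through $B_\f$. A cocycle conjugacy $(\f,c)$ over $X$ defines a proper $X$-correspondence in the same way, with the action $b\mapsto c_g\beta_g(b)$.
\end{definition}

If $A$ is tight, then $\f$ is $X$-full precisely when $\f(A(U))$ generates $B(U)$ as an ideal for every $U$.

\begin{definition}[{cf.\ \cite{Kas88,Kir00,MN09}}]\label{def:kk}
A \emph{cycle} from $A$ to $B$ is a graded $X$-correspondence $(\E^+\oplus\E^-,\f^+\oplus\f^-)$ together with an odd operator $F$ satisfying Kasparov's conditions. That is, writing $\f=\f^+\oplus\f^-$, the operators
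\[
[F,\f(a)],\quad (F^2-1)\f(a),\quad (F-F^*)\f(a),\quad (g\cdot F-F)\f(a)
\]
are compact, and the last one is norm-continuous in $g$. A \emph{homotopy} is a cycle from $A$ to $IB$. The group of homotopy classes is $KK^G(X;A,B)$. A proper $X$-correspondence $\E$ is a cycle with $\E^-=0$, and its class is denoted by $[\E]$.
\end{definition}

\begin{remark}\label{rem:product}
Condition \eqref{eq:X} does not involve $F$. It is preserved by direct sums, submodules, internal tensor products, external tensor products with equivariant bimodules, and gluing of homotopies. Therefore Kasparov's construction of the product \cite[Section 2]{Kas88} applies unchanged. We obtain an additive category in which the product of proper correspondences is their tensor product, and in which equivariant Morita equivalences respecting the ideals are invertible. If $D_1$ and $D_2$ are $KK^G$-equivalent, then $A\otimes D_1$ and $A\otimes D_2$ are $KK^G(X)$-equivalent.
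\end{remark}

An action is called \emph{$G$-stable} if it has the form $\alpha_0\otimes\Ad\lambda^\infty$ on $A_0\otimes\K(\Hil)$. This assumption allows us to avoid cocycles most of the time. For an adjointable operator $T:\E\to\F$ between $G$-modules, define
\[
\widetilde T:\E\otimes\Hil\to\F\otimes\Hil,\qquad (\widetilde T\xi)(h)=(h\cdot T\otimes1_{\ell^2})\xi(h),
\]
where we identify $\E\otimes\Hil$ with $L^2(G,\E\otimes\ell^2)$. The operator $\widetilde T$ is invariant for the diagonal actions, and it is unitary if $T$ is.

\begin{lemma}[{cf.\ \cite{MP84}}]\label{lem:stable}\leavevmode
\begin{enumerate}
\item Every action $\alpha$ on a stable \Cs-algebra $A$ is cocycle conjugate to $\alpha\otimes\Ad\lambda^\infty$.
\item Let $A$ and $B$ be $G$-stable, and let $\E$ be a proper $X$-correspondence from $A$ to $B$. Then there is an $X$-homomorphism $A\to B$ whose essential part is isomorphic to that of $\E$.
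\end{enumerate}
\end{lemma}
\begin{proof}
(i) Stability gives a unitary $A\otimes\Hil\to A$ of Hilbert $A$-modules. It identifies $A\otimes\K(\Hil)$ with $A$, and it carries the action on $A\otimes\Hil$ to $a\mapsto c_g\alpha_g(a)$ for a strictly continuous cocycle $c$.

(ii) Write $A=A_0\otimes\K(\Hil)$. As $A_0\otimes\Hil$ is an equivariant imprimitivity bimodule, the essential part of $\E$ has the form $\E'\otimes\Hil$. Kasparov's stabilisation theorem gives an adjointable isometry $T:\E'\to B\otimes\ell^2$. Then $\widetilde T$ identifies $\E'\otimes\Hil$ with an invariant direct summand of $B\otimes\ell^2\otimes\Hil$. The latter is isomorphic to $B$ as a $G$-module, since $B$ is $G$-stable and $\lambda^\infty\otimes\lambda^\infty\cong\lambda^\infty$. The required map is $A\to\K(\E'\otimes\Hil)\subseteq B$.
\end{proof}

A \emph{Cuntz pair} $(\E,\f_+,\f_-)$ consists of one $G$-module $\E$ and two left actions, each making it an $X$-correspondence, such that $\f_+(a)-\f_-(a)$ is compact for all $a\in A$. Its class is that of the cycle $(\E\oplus\E,\f_+\oplus\f_-)$ with the flip operator.

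\begin{lemma}[{cf.\ \cite{Mey00,Tho98}}]\label{lem:cuntz}
Let $A$ be $G$-stable.
\begin{enumerate}
\item Every element of $KK^G(X;A,B)$ is the class of a Cuntz pair.
\item Suppose that non-degenerate, proper $X$-correspondences $(\E_0,\f_0)$ and $(\E_1,\f_1)$ have the same class. Then there is a Cuntz pair from $A$ to $IB$ whose endpoints are isomorphic to $(\E_0,\f_0,0)$ and $(\E_1,\f_1,0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $A=A_0\otimes\K(\Hil)$. Sending a cycle $x=(\E,\f,F)$ to $x\otimes\Hil=(\E\otimes\Hil,\f\otimes\id,F\otimes1)$ is the product with an imprimitivity bimodule. It therefore induces a bijection $KK^G(X;A_0,B)\to KK^G(X;A,B)$. The correspondences in (ii) are of the form $x\otimes\Hil$ with $x$ proper. Hence it suffices to associate with each cycle $x$ a Cuntz pair having the class of $x\otimes\Hil$, in such a way that the construction commutes with evaluation at the endpoints of a homotopy and returns $(\E\otimes\Hil,\f\otimes\id,0)$ when $\E^-=0$.

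After replacing $F$ by the truncation of $(F+F^*)/2$ to $[-1,1]$, we may assume that $F$ is a self-adjoint contraction. Let $T:\E^+\to\E^-$ be its corner. Put $\NN^\pm=\E^\pm\oplus\E^\mp$, with left action $\psi^\pm=\f^\pm\oplus0$, and consider the unitary
\[
W=\begin{pmatrix}T&(1-TT^*)^{1/2}\\(1-T^*T)^{1/2}&-T^*\end{pmatrix}:\NN^+\to\NN^-.
\]
This defines a cycle with the same class as $x$, because it is a compact perturbation, in Kasparov's sense, of the sum of $x$ and a cycle with zero left action.

For $a\in A_0$, the functions $h\mapsto(h\cdot W-W)\psi^+(a)$ and $h\mapsto\psi^-(a)(h\cdot W-W)$ are norm-continuous and take compact values. Hence
\[
(\widetilde W-W\otimes1)(\psi^+(a)\otimes k)\quad\text{and}\quad(\psi^-(a)\otimes k)(\widetilde W-W\otimes1)
\]
are compact whenever $k\in\K(\Hil)$ is supported on a compact subset of $G$, and so for all $k$. Thus $\widetilde W$ may replace $W\otimes1$ without changing the class. Since $\widetilde W$ is an invariant unitary, the triple
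\[
\big(\NN^+\otimes\Hil,\ \psi^+\otimes\id,\ \widetilde W^*(\psi^-\otimes\id)(\cdot)\widetilde W\big)
\]
is a Cuntz pair with the required properties.
\end{proof}

\section{Embeddings into proper correspondences}

The goal of this section is Theorem \ref{thm:embedding}. We first recall the two dynamical hypotheses. Both pass to tensor products with arbitrary actions.

\begin{definition}[{see \cite{OS21,GS24}}]\label{def:amenable}
An action $\beta:G\curvearrowright B$ is \emph{amenable} if there is a net of contractions $\zeta_i\in B\otimes\Hil_G$ such that $\ip{\zeta_i}{\zeta_i}\to1$ strictly, $\|b\zeta_i-\zeta_ib\|\to0$ and $\|(g\zeta_i-\zeta_i)b\|\to0$ for all $b\in B$.

Let $B_{\infty,\beta}$ be the algebra of bounded sequences in $B$ with equicontinuous orbits, modulo null sequences. Let $F_{\infty,\beta}(B)$ be the quotient of $B_{\infty,\beta}\cap B'$ by the annihilator of $B$. The action is \emph{isometrically shift-absorbing} if there is an equivariant linear map $\mathfrak{s}:\Hil_G\to F_{\infty,\beta}(B)$ with $\mathfrak{s}(f)^*\mathfrak{s}(f')=\ip{f}{f'}1$.
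\end{definition}

\begin{definition}
For $X$-correspondences $\E$ and $\F$ from $A$ to $B$, write $\E\prec\F$ if the following holds. Given $\xi_1,\dots,\xi_m\in\E$, a compact set $C\subseteq A\times G$ and $\e>0$, there are $N$ and $\eta_1,\dots,\eta_m\in\F^N$ such that
\[
\|\ip{\xi_i}{a\,g\xi_j}-\ip{\eta_i}{a\,g\eta_j}\|<\e\quad\text{for all }(a,g)\in C\text{ and all }i,j.
\]
\end{definition}

This relation is transitive and can be tested on a dense set of vectors. Testing on sums of elementary tensors shows that it is preserved under tensoring on the left with a fixed correspondence.

\begin{lemma}[{cf.\ the key lemma of \cite[Section 3]{GS24}}]\label{lem:containment}
Let $A$ be exact, let $B$ be nuclear, and let $\beta$ be amenable and isometrically shift-absorbing. If $\theta:A\to B$ is an $X$-full $X$-homomorphism, then $\E\prec B_\theta$ for every $X$-correspondence $\E$ from $A$ to $B$.
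\end{lemma}
\begin{proof}
As correspondences from $B$ to $B$, we have $B\prec B\otimes\Hil_G\prec B$. For the first relation, replace a vector $b$ by $\zeta_ib$. For the second, replace $\sum_kb_k\otimes f_k$ by a term far out in a sequence representing $\sum_k\mathfrak{s}(f_k)b_k\in B_{\infty,\beta}$. Equicontinuity makes this approximation uniform on compact sets. Tensoring on the left gives $\E\prec\E\otimes\Hil_G$ and $B_\theta\otimes\Hil_G\prec B_\theta$. It remains to prove that $\E\otimes\Hil_G\prec B_\theta\otimes\Hil_G$.

We use \cite[Theorem 3.3]{Gab20}, which goes back to Kirchberg and R{\o}rdam \cite{KR05}. It says the following. Let $A$ be exact, $\pi:A\to D$ a nuclear $\ast$-homomorphism, and $\rho:A\to D$ a nuclear completely positive map with $\rho(a)\in\overline{D\pi(a)D}$ for all $a\geq0$. Then $\rho$ is a point-norm limit of finite sums $\sum_ld_l^*\pi(\cdot)d_l$.

Given $\xi_1,\dots,\xi_m\in\E$, take $D=M_m(B)$, $\pi=\theta\oplus0$ and $\rho(a)=(\ip{\xi_i}{a\xi_j})_{i,j}$. The hypothesis on ideals holds by \eqref{eq:X} and $X$-fullness. The first rows of the $d_l$ provide vectors $\eta_i\in B_\theta^N$ with
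\begin{equation}\label{eq:noneq}
\ip{\eta_i}{a\eta_j}\approx\ip{\xi_i}{a\xi_j}
\end{equation}
on any given finite subset of $A$. Replacing $\eta_i$ by $\theta(e)\eta_i$, with $e$ in an approximate unit, we can also ensure that $\|\eta_i\|\leq\|\xi_i\|+1$. Hence \eqref{eq:noneq} can be arranged on any compact subset of $A$.

The functions $\xi^f(h)=f(h)\,h\xi$, for $f\in C_c(G)$ and $\xi\in\E$, span a dense subspace of $\E\otimes\Hil_G=L^2(G,\E)$. They satisfy
\[
\ip{\xi_i^{f}}{a\,g\xi_j^{f'}}=\int_G\overline{f(h)}f'(g^{-1}h)\,\beta_h\big(\ip{\xi_i}{\alpha_h^{-1}(a)\xi_j}\big)\,dh.
\]
The same formula holds for the $\eta_i$, so \eqref{eq:noneq} gives the claim.
\end{proof}

Call an $X$-homomorphism $\theta:A\to B$ \emph{ample} if it is $X$-full and commutes with a sequence of invariant isometries $s_n\in\M(B)$ having mutually orthogonal ranges.

\begin{lemma}\label{lem:local}
Let $A$ and $B$ be as in Lemma \ref{lem:containment}, let $\theta$ be ample, and let $(\E,\f)$ be an $X$-correspondence. Let $y=\f(e)d$ with $e\in A$ and $d\in\K(\E)$. For every finite set $S\subseteq A$, compact set $K\subseteq G$ and $\e>0$, there is $v\in\K(\E,B)$ such that, for all $a\in S$ and $g\in K$,
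\begin{gather*}
\|v^*v-y^*y\|<\e,\qquad \|g\cdot v-v\|<\|g\cdot y-y\|+\e,\\
\|\theta(a)v-v\f(a)\|<\|\f(a)y-y\f(a)\|+\e.
\end{gather*}
\end{lemma}
\begin{proof}
We may assume that $d=\sum_i\xi_i\ip{\zeta_i}{\cdot}$ has finite rank. Choose $\eta_i\in B_\theta^N$ for the vectors $\xi_i$ by Lemma \ref{lem:containment}, and put $b_i=\sum_ns_n\eta_{i,n}$. Then $b_i^*\theta(a)\beta_g(b_j)=\ip{\eta_i}{a\,g\eta_j}$. So the operator $k=\sum_ib_i\ip{\zeta_i}{\cdot}$ satisfies
\[
k^*\theta(a)(g\cdot k)\approx d^*\f(a)(g\cdot d)
\]
as closely as we like on any prescribed compact subset of $A\times G$. Put $v=\theta(e)k$. Then $v^*v\approx y^*y$. For $z=g\cdot v-v$ or $z=\theta(a)v-v\f(a)$, expanding $z^*z$ gives four terms. Each is close to the corresponding term with $d$ and $\f$ in place of $k$ and $\theta$. This proves the other two estimates.
\end{proof}

An \emph{embedding} $w:\E\to\F$ of $X$-correspondences is an equivariant bimodule map that preserves inner products. It need not have an adjoint. It nevertheless induces an equivariant $\ast$-homomorphism
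\[
w_*:\K(\E)\to\K(\F),\qquad \xi\ip{\zeta}{\cdot}\mapsto w\xi\ip{w\zeta}{\cdot},
\]
which is an $A$-bimodule map and satisfies $w_*(k)w=wk$. This allows us to push compact perturbations forward along $w$.

\begin{lemma}\label{lem:surgery}
Let $w:(\E,\f)\to(\F,\eta)$ be an embedding, with $\F$ proper. Let $\E'$ be an $X$-correspondence with the same underlying Hilbert module as $\E$, with left action $\f'$ and with $G$-action $\xi\mapsto c_g\,g\xi$. Assume that $\f'(a)-\f(a)$ is compact for all $a$, and that $g\mapsto c_g-1$ is a norm-continuous map into $\K(\E)$. Then
\[
\eta'=\eta+w_*\circ(\f'-\f),\qquad c_g'=1+w_*(c_g-1)
\]
turn $\F$ into a proper $X$-correspondence $\F'$, and $w:\E'\to\F'$ is an embedding. If $c=1$, then the Cuntz pair $(\E,\f',\f)$ has class $[\F']-[\F]$.
\end{lemma}
\begin{proof}
Let $E=\{(k+\f(a),a):k\in\K(\E),\,a\in A\}\subseteq\LL(\E)\oplus A$. The formula
\[
r(k+\f(a),a)=w_*(k)+\eta(a)
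\]
defines an equivariant $\ast$-homomorphism $r:E\to\K(\F)$. The map $\sigma(a)=(\f'(a),a)$ is a $\ast$-homomorphism $A\to E$. The elements $(c_g,1)$ form a cocycle in the unitisation of $E$, and $\sigma(\alpha_g(a))=\Ad(c_g,1)(g\cdot\sigma(a))$. Applying $r$ shows that $\eta'=r\circ\sigma$ is a $\ast$-homomorphism, that $c'$ is a cocycle, and that $\eta'$ is equivariant for the perturbed action.

For $a\in A(U)$, the operator $\f'(a)-\f(a)$ lies in the ideal of $\K(\E)$ that corresponds to $B(U)$. So does its image under $w_*$ in $\K(\F)$, which gives \eqref{eq:X} for $\eta'$. The identity $w_*(k)w=wk$ shows that $w$ is still an embedding.

Now let $c=1$. Both $\eta$ and $\eta'$ act on the $G$-module
\[
\{\xi\in C([0,1],\F):\xi(0)\in w\E\}
\]
over $IB$. Their difference is compact there, being a limit of finite rank operators built from constant sections. This is a homotopy from $(\E,\f',\f)$ to $(\F,\eta',\eta)$. The latter has class $[\F']-[\F]$, because $\eta$ and $\eta'$ take compact values and the flip can be scaled to zero.
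\end{proof}

Taking $\f=0$ and $\eta=0$ in the last statement shows that a proper correspondence has the same class as its essential part.

\begin{theorem}\label{thm:embedding}
Let $A$ be exact, let $B$ be nuclear, and let $\beta$ be amenable and isometrically shift-absorbing. Suppose that there is an ample $X$-homomorphism $\theta:A\to B$. Then every $X$-correspondence from $A$ to $B$ embeds into a proper one.
\end{theorem}
\begin{proof}
Let $\E_1$ be the given correspondence, and let $(\E,\f)$ be its infinite multiple $\E_1\otimes\ell^2$. Denote by $\E^0$ the $G$-module $\E$ with the zero left action, and put
\[
(\NN,\pi)=\bigoplus_{n\geq1}(B_\theta\oplus\E^0).
\]
The map $(b_n,\xi_n)_n\mapsto(\sum_ns_nb_n,(\xi_n)_n)$ embeds $\NN$ into the proper correspondence $B_\theta\oplus(\E^0\otimes\ell^2)$. We show that $\E_1\oplus\NN$ is a compact perturbation of $\NN$, following the usual proof of Voiculescu's theorem (cf.\ \cite{GS22}).

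Choose increasing finite sets $S_n$ with dense union in the unit ball of $A$, and increasing compact sets $K_n$ whose interiors cover $G$. Taking square roots of consecutive differences in a suitable approximate unit of $\K(\E)$, we find positive contractions $d_n\in\K(\E)$ with $\sum_nd_n^2=1$ strictly and
\[
\|[d_n,\f(a)]\|<2^{-n},\qquad\|g\cdot d_n-d_n\|<2^{-n}\qquad(a\in S_n,\ g\in K_n,\ n\geq2).
\]
Choose positive contractions $e_n\in A$ such that, with $f_n=(1-e_n^2)^{1/2}$ in the unitisation, the elements
\[
[e_n,a],\quad f_na,\quad\alpha_g(e_n)-e_n,\quad\alpha_g(f_n)-f_n\qquad(a\in S_n,\ g\in K_n)
\]
have norm less than $2^{-n}$. Apply Lemma \ref{lem:local} to $\f(e_n)d_n$, $S_n$, $K_n$ and $\e=2^{-n-1}$ to obtain $v_n$, and put
\[
W_n=(v_n,\f(f_n)d_n)\in\K(\E,B_\theta\oplus\E^0).
\]
Then $\|W_n^*W_n-d_n^2\|<2^{-n-1}$ for all $n$. For $n\geq2$, $a\in S_n$ and $g\in K_n$, both $(\theta(a)\oplus0)W_n-W_n\f(a)$ and $g\cdot W_n-W_n$ have norm less than $5\cdot2^{-n}$.

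It follows that the column $W=(W_n)_n:\E\to\NN$ is adjointable, and that $W^*W$ is an invertible element of $1+\K(\E)$. Moreover, $\pi(a)W-W\f(a)$ is compact for all $a$, and $g\mapsto g\cdot W-W$ is norm-continuous with compact values. The isometry $V=W(W^*W)^{-1/2}$ differs from $W$ by a compact operator, so it has these last two properties as well.

Let $\iota:\E_1\to\E$ be the inclusion of the first summand, and let $R$ be the unilateral shift on $\E=\E_1\otimes\ell^2$. Both are invariant bimodule maps. Hence the unitary
\[
Y=(V\iota,\ VRV^*+1-VV^*):\E_1\oplus\NN\to\NN
\]
intertwines the left actions modulo compact operators, and $g\mapsto g\cdot Y-Y$ is norm-continuous with compact values. So $Y$ identifies $\E_1\oplus\NN$ with a perturbation $\NN'$ of $\NN$ as in Lemma \ref{lem:surgery}, with $c_g=Y(g\cdot Y)^*$. By that lemma $\NN'$, and hence $\E_1$, embeds into a proper $X$-correspondence.
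\end{proof}

\section{The group of full homomorphisms}

We now show that $X$-full homomorphisms form a homotopy invariant group. The following assumptions are in force throughout the section.

\begin{notation}\label{not:standing}
The $X$-algebras $A$ and $B$ are $G$-stable, $A$ is exact and $B$ is nuclear. The action $\beta$ is amenable, isometrically shift-absorbing, and of the form $\beta_1\otimes\id$ on $B=B_1\otimes\Oinf$. There exists an $X$-full $X$-homomorphism $A\to B$.

We use the following case of the non-equivariant uniqueness theorem \cite[Theorem B]{Gab24}:
\begin{equation}\label{eq:KP}
\parbox{0.83\textwidth}{if $D$ is $C[0,1]$ or $\Oinf$, then any two unital embeddings $D\to\Oinf$ are asymptotically unitarily equivalent.}
\end{equation}
An isomorphism $\Oinf\otimes\Oinf\to\Oinf$ induces an equivariant isomorphism $\mu:B\otimes\Oinf\to B$, which maps $J\otimes\Oinf$ onto $J$ for every ideal $J$. For an $X$-homomorphism $\f:A\to B$ and a projection $p\in\Oinf$, put $\f^{(p)}(a)=\mu(\f(a)\otimes p)$. If $\f$ is $X$-full, then so is $\f^{(p)}$ for $p\neq0$, and $\f^{(1)}$ is ample.
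\end{notation}

\begin{definition}
Let $\f,\psi:A\to B$ be $X$-homomorphisms. They are \emph{strongly asymptotically unitarily equivalent} if there is a norm-continuous path of unitaries $u_t\in1+B$, for $t\geq0$, such that $u_0=1$, $u_t\f(a)u_t^*\to\psi(a)$ for all $a$, and $\beta_g(u_t)-u_t\to0$.

An \emph{asymptotic intertwiner} from $\f$ to $\psi$ is a bounded, norm-continuous path $v_t\in\M(B)$ such that
\[
v_t\f(a)-\psi(a)v_t\to0\quad\text{and}\quad(\beta_g(v_t)-v_t)\f(a)\to0\qquad(a\in A).
\]
We identify $v$ and $v'$ if $(v_t-v'_t)\f(a)\to0$ for all $a$. Asymptotic intertwiners are closed under products and adjoints, so they form a $\ast$-category. We write $\f\sim\psi$ if $\f$ and $\psi$ are unitarily isomorphic in this category.
\end{definition}

The category has direct sums, given by $r_1\f(\cdot)r_1^*+r_2\psi(\cdot)r_2^*$ for invariant isometries $r_1,r_2\in\M(B)$ with orthogonal ranges. Hence the $\sim$-classes $\cl(\f)$ form an abelian monoid $\V$. If $\f$ and $\psi$ have orthogonal ranges, then $\f+\psi$ is also a direct sum. By \eqref{eq:KP} we have $\f^{(1)}\sim\f$, and $\cl(\f^{(p)})$ depends only on the Murray--von Neumann class of $p$.

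\begin{lemma}\label{lem:unitary}
Let $\f,\psi:A\to B$ be $X$-homomorphisms.
\begin{enumerate}
\item If their essential parts are isomorphic, then $\f\sim\psi$.
\item We have $\f\sim\psi$ if and only if $\f$ and $\psi$ are strongly asymptotically unitarily equivalent.
\item If $\f\sim\psi$, then $[\f]=[\psi]$ in $KK^G(X;A,B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(e_t)_{t\geq0}$ be a norm-continuous, asymptotically invariant approximate unit of positive contractions in $A$.

(i) Let $W:\overline{\f(A)B}\to\overline{\psi(A)B}$ be an isomorphism of correspondences. Then $v_t=W(\f(e_t))\in B$ is an asymptotic intertwiner. It is unitary because $v_t^*v_t=\f(e_t^2)$ and $v_tv_t^*W(\xi)=W(\f(e_t^2)\xi)$ for $\xi\in\overline{\f(A)B}$.

(ii) One direction is clear. For the other, let $v$ be a unitary asymptotic intertwiner. After slowing down $e_t$, we may assume that $v_t\f(e_t)$ is asymptotically invariant in norm. Since $B$ is $G$-stable, there are invariant isometries $r_n\in\M(B)$ with $\sum_nr_nr_n^*=1$ strictly. Rotating $r_n$ into $r_{n+1}$ gives a norm-continuous path of invariant isometries $s_t$ with $bs_t\to0$ for all $b\in B$. After speeding up $s_t$, we may assume that $\f(e_t)s_t\to0$ and $\psi(e_t)s_t\to0$.

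Put $x_t=s_tv_t\f(e_t)\in B$. Modulo paths tending to zero, we have
\[
x^2=0,\qquad x^*\f(a)=0,\qquad x^*x\f(a)=\f(a).
\]
Thus $(x-x^*)^2\f(a)=-\f(a)$, and the unitary $u'=\exp(\frac{\pi}{2}(x-x^*))$ satisfies $u'\f(a)=sv\f(a)$. It follows that $u'\f(a)u'^*=s\psi(a)s^*$. The same construction applied to $s_t\psi(e_t)$ gives $u''$ with $u''\psi(a)u''^*=s\psi(a)s^*$. Both paths lie in $1+B$ and are asymptotically invariant. Cutting off the exponents near $t=0$ makes them start at $1$. Now take $u=u''^*u'$.

(iii) Let $u_t$ be as in (ii). Equip $C([0,\infty],B)$ with the left action $u_t\f(\cdot)u_t^*$ and with the $G$-action twisted by the cocycle $u_t\beta_g(u_t)^*$, both extended continuously to $t=\infty$. This is a homotopy from $B_\f$ to $B_\psi$.
\end{proof}

Call $\rho$ \emph{null} if $\rho\oplus\rho\sim\rho$. For example, let $q\in\Oinf$ be a non-zero projection with $[q]_0=0$. Then $q\Oinf q$ contains $\Otwo$ unitally, so $\f^{(q)}$ is null for every $\f$.

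\begin{proposition}[{cf.\ \cite{Phi00,Gab24,GS24}}]\label{prop:group}
If $\f$ is $X$-full and $\rho$ is null, then $\f\oplus\rho\sim\f$. The classes of $X$-full $X$-homomorphisms form a group $\Vf\subseteq\V$. Its neutral element $\omega$ is the class of any null, $X$-full $X$-homomorphism.
\end{proposition}
\begin{proof}
Replacing $\f$ by $\f^{(1)}$, we may assume that it is ample, with isometries $s_n$. Apply Lemma \ref{lem:local} to $B_\rho$ and $y=\rho(e_n^2)$, where $(e_n)$ is an asymptotically invariant approximate unit of $A$. We obtain a bounded sequence $v_n\in B$ with
\[
v_n^*v_n\rho(a)\to\rho(a),\qquad\f(a)v_n-v_n\rho(a)\to0,\qquad\beta_g(v_n)-v_n\to0.
\]
The path $(1-\tau)^{1/2}s_nv_n+\tau^{1/2}s_{n+1}v_{n+1}$, at time $n+\tau$ with $\tau\in[0,1]$, is an isometric asymptotic intertwiner $v$ from $\rho$ to $\f$. Since $\rho$ is null, it has isometric endomorphisms $t_1,t_2$ with $t_1t_1^*+t_2t_2^*=1$. Then $vt_1v^*+1-vv^*$ and $vt_2$ are isometries from $\f$ and from $\rho$ into $\f$, with complementary ranges. Hence $\f\oplus\rho\sim\f$.

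In particular, all null, $X$-full maps have the same class $\omega$, and $\omega$ is neutral in $\Vf$. Choose orthogonal projections $p,p'\in\Oinf$ with $[p]_0=1$ and $[p']_0=-1$. Then $p$ is equivalent to $1$, so
\[
\cl(\f)+\cl(\f^{(p')})=\cl(\f^{(p+p')})=\omega
\]
for every $X$-full $\f$.
\end{proof}

Let $\F$ be a proper $X$-correspondence from $A$ to $B$. Choose an $X$-homomorphism $\f$ with the same essential part (Lemma \ref{lem:stable}), and put
\[
\gamma(\F)=\cl(\f)+\omega\in\Vf.
\]
By Lemma \ref{lem:unitary}(i), this is well defined and additive. If $\f$ is $X$-full, then $\gamma(B_\f)=\cl(\f)$.

\begin{proposition}\label{prop:homotopy}
If $\F$ is a proper $X$-correspondence from $A$ to $IB$ with endpoints $\F_0$ and $\F_1$, then $\gamma(\F_0)=\gamma(\F_1)$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:stable} applied to $IB$, we may assume that $\F$ comes from an $X$-homomorphism $\Phi:A\to B\otimes C[0,1]$, with endpoints $\Phi_0$ and $\Phi_1$. Let $q\in\Oinf$ be a non-zero projection with $[q]_0=0$, so that $1-q$ is equivalent to $1$. Choose a unital embedding $\kappa:C[0,1]\to q\Oinf q$ that commutes with a unital copy of $\Otwo$. This is possible since $\Otwo\otimes\Otwo\cong\Otwo$. The map $\rho=\mu\circ(\id\otimes\kappa)\circ\Phi$ is then a null $X$-homomorphism.

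For $j=0,1$, define a unital embedding $\iota_j:C[0,1]\to\Oinf$ by
\[
\iota_j(f)=f(j)(1-q)+\kappa(f).
\]
By \eqref{eq:KP}, $\iota_0$ and $\iota_1$ are asymptotically unitarily equivalent. The implementing unitaries are invariant multipliers of $B\otimes\Oinf$, so the two maps
\[
\mu\circ(\id\otimes\iota_j)\circ\Phi=\Phi_j^{(1-q)}+\rho\qquad(j=0,1)
\]
have the same class in $\V$. That is, $\cl(\Phi_0)+\cl(\rho)=\cl(\Phi_1)+\cl(\rho)$. Add $\omega$ to both sides, and use that $\cl(\rho)+\omega=\omega$ by Proposition \ref{prop:group}.
\end{proof}

\section{Main theorem}

We first classify homomorphisms, and then deduce Theorem \ref{thm:main} by intertwining.

\begin{theorem}\label{thm:morphisms}
Let $A$ and $B$ be as in Notation \ref{not:standing}. Then every element of $KK^G(X;A,B)$ is the class of an $X$-full $X$-homomorphism $A\to B$, and this homomorphism is unique up to strong asymptotic unitary equivalence.
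\end{theorem}
\begin{proof}
By Lemma \ref{lem:unitary}, there is a group homomorphism $\chi:\Vf\to KK^G(X;A,B)$ with $\chi(\cl(\f))=[\f]$, and we must show that it is bijective. Note that $\chi(\gamma(\F))=[\F]$ for every proper $X$-correspondence $\F$.

There is an ample $X$-homomorphism $A\to B$. Viewing its values as constant functions, we get one into $IB$. So Theorem \ref{thm:embedding} applies to both $B$ and $IB$.

Let $P=(\E,\f_+,\f_-)$ be a Cuntz pair from $A$ to $B$. Choose an embedding $w$ of $(\E,\f_-)$ into a proper $X$-correspondence $\F$. Let $\F^P$ be the proper $X$-correspondence that Lemma \ref{lem:surgery} produces from $\f'=\f_+$ and $c=1$. Define
\[
\ind(P)=\gamma(\F^P)-\gamma(\F)\in\Vf.
\]

This does not depend on the embedding. Indeed, let $w_0:\E\to\F_0$ and $w_1:\E\to\F_1$ be two choices. The family $(1-\tau)^{1/2}w_0\oplus\tau^{1/2}w_1$, for $\tau\in[0,1]$, embeds $C([0,1],\E)$ into $C([0,1],\F_0\oplus\F_1)$. Lemma \ref{lem:surgery} turns it into a proper $X$-correspondence from $A$ to $IB$ with endpoints $\F_0^P\oplus\F_1$ and $\F_0\oplus\F_1^P$. Proposition \ref{prop:homotopy} now gives
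\[
\gamma(\F_0^P)-\gamma(\F_0)=\gamma(\F_1^P)-\gamma(\F_1).
\]

The index has the following three properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The element $\chi(\ind(P))$ is the class of $P$. This is the last assertion of Lemma \ref{lem:surgery}.
\item If $(\E,\f)$ is proper, then $\ind(\E,\f,0)=\gamma(\E)$. To see this, take $w=\id$.
\item If $P$ is a Cuntz pair from $A$ to $IB$, then $\ind(P_0)=\ind(P_1)$. To see this, choose an embedding $w$ into a proper correspondence $\F$ over $IB$. Evaluating $w$ at $j=0,1$ gives an embedding for $P_j$, and $(\F^P)_j=(\F_j)^{P_j}$. Now apply Proposition \ref{prop:homotopy} to $\F$ and to $\F^P$.
\end{enumerate}

By Lemma \ref{lem:cuntz}(i) and (a), the map $\chi$ is surjective. Suppose that $\f_0$ and $\f_1$ are $X$-full with $[\f_0]=[\f_1]$. Apply Lemma \ref{lem:cuntz}(ii) to their essential parts. Then (b) and (c) give $\cl(\f_0)=\gamma(B_{\f_0})=\gamma(B_{\f_1})=\cl(\f_1)$. Hence $\chi$ is injective.
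\end{proof}

The proof of the main theorem uses two further results from the literature. The second is stated only for the special case that we need.

\begin{theorem}[{\cite[Theorem 5.6]{PS25}}]\label{thm:PS}
Let $\alpha$ and $\beta$ be amenable, isometrically shift-absorbing, equivariantly $\Otwo$-stable actions on separable, nuclear, stable \Cs-algebras $A$ and $B$. Then every equivariant homeomorphism $\Prim(A)\to\Prim(B)$ is induced by a cocycle conjugacy.
\end{theorem}

\begin{theorem}[{\cite[Section 4]{Sza21a}}]\label{thm:intertwining}
Let $\f:A\to B$ and $\psi:B\to A$ be equivariant $\ast$-homomorphisms between separable \Cs-algebras. Suppose that $\psi\circ\f$ and $\f\circ\psi$ are strongly asymptotically unitarily equivalent to the identity maps. Then there are a cocycle conjugacy $(\Phi,c)$ and a norm-continuous path of unitaries $u_t\in1+B$ such that $u_t\f(a)u_t^*\to\Phi(a)$ for all $a$ and $u_t\beta_g(u_t)^*\to c_g$.
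\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) By equivariant $\Oinf$-stability and Lemma \ref{lem:stable}(i), $\alpha$ is cocycle conjugate to $\alpha\otimes\Ad\lambda^\infty\otimes\id_{\Oinf}$, and similarly for $\beta$. Transport the ideals $A(U)$ and $B(U)$, and the class $x$, along these cocycle conjugacies. We may thus assume that both actions have the form required of $\beta$ in Notation \ref{not:standing}.

Since $A$ and $B$ are tight, $A(U)\mapsto B(U)$ defines an equivariant homeomorphism of primitive ideal spaces. Theorem \ref{thm:PS} gives a cocycle conjugacy over $X$ between $A\otimes\Otwo$ and $B\otimes\Otwo$. Using a non-unital embedding $\Otwo\to\Oinf$, the composition
\[
A\to A\otimes\Otwo\to B\otimes\Otwo\to B\otimes\Oinf\xrightarrow{\ \mu\ }B
\]
defines a proper, $X$-full $X$-correspondence. By Lemma \ref{lem:stable}(ii), there is an $X$-full $X$-homomorphism $A\to B$. By symmetry there is one from $B$ to $A$, and the identity maps are $X$-full too. So Theorem \ref{thm:morphisms} applies to all four ordered pairs formed from $A$ and $B$.

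Choose $X$-full $X$-homomorphisms $\f:A\to B$ and $\psi:B\to A$ with $[\f]=x$ and $[\psi]=x^{-1}$. By tightness, both compositions are $X$-full. They have the classes of the identity maps, so they are strongly asymptotically unitarily equivalent to them. Let $(\Phi,c)$ and $u_t$ be given by Theorem \ref{thm:intertwining}. The ideal $\Phi(A(U))$ equals the ideal generated by $\f(A(U))$, which is $B(U)$. Thus $(\Phi,c)$ is a cocycle conjugacy over $X$. The homotopy from the proof of Lemma \ref{lem:unitary}(iii) shows that its class is $[\f]=x$.

(ii) The condition is clearly necessary, so assume that it holds. Let $p_A=1_A\otimes e_{11}$ and $p_B=1_B\otimes e_{11}$, and identify $A$ and $B$ with the corresponding corners of $A\otimes\K$ and $B\otimes\K$. Write $\beta$ also for $\beta\otimes\id_\K$. By (i), there is a cocycle conjugacy $(\Phi,c)$ over $X$ from $A\otimes\K$ to $B\otimes\K$ whose class corresponds to $x$.

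The projections $\Phi(p_A)$ and $p_B$ are full and properly infinite, and they have the same class in $K_0$. By \cite[Theorem 1.4]{Cun81}, there is $z\in B\otimes\K$ with $z^*z=p_B$ and $zz^*=\Phi(p_A)$. Since $c_g\beta_g(zz^*)c_g^*=zz^*$, the formulas
\[
\f(a)=z^*\Phi(a)z,\qquad c'_g=z^*c_g\beta_g(z)
\]
define a cocycle conjugacy over $X$ from $A$ to $B$. Left multiplication by $z$ identifies its correspondence with $\Phi(p_A)(B\otimes\K)p_B$, which has class $x$.
\end{proof}

\section{The range of the invariant and an application}

The construction below combines that of Harnisch and Kirchberg \cite{HK24} with the one used for simple algebras in \cite{Mey21,OS21,GS24}.

\begin{theorem}\label{thm:model}
Let $X$ be as in Theorem \ref{thm:range}, and let $A$ be a nuclear, continuous $X$-algebra with an amenable action. Then $A$ is $KK^G(X)$-equivalent to a stable, nuclear, tight $X$-algebra whose action is amenable, isometrically shift-absorbing and equivariantly $\Oinf$-stable.
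\end{theorem}
\begin{proof}
By \cite[Theorem A]{Pag24}, there exists a nuclear, tight $X$-algebra $D$. Let $G$ act on $C_0(G)$ by translation, which is an amenable action, and put
\[
C=\big(A\oplus(D\otimes C_0(G)\otimes\Otwo)\big)\otimes\K.
\]
This is a stable, nuclear, continuous $X$-algebra, and its action $\sigma$ is amenable. It is $KK^G(X)$-equivalent to $A$ by Remark \ref{rem:product}, since $\Otwo$ is $KK$-contractible. Thanks to the second summand, $C(U)\subseteq C(U')$ implies $U\subseteq U'$.

For an ideal $J$ of $C$, let $\Psi(J)$ be the largest ideal of the form $C(U)$ contained in $J$. By continuity of $C$, the map $\Psi$ is well defined and preserves arbitrary intersections. It is equivariant, $\Psi(0)=0$, and $\Psi(J)=C$ only for $J=C$. As $C$ is separable, stable and nuclear, \cite[Proposition 2.15]{HK24} together with \cite[Theorem 6.11]{KR05} realises such a map by a non-degenerate $\ast$-homomorphism $h:C\to\M(C)$, in the sense that $h(c)C\subseteq J$ if and only if $c\in\Psi(J)$.

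Let $\E_1$ be the $G$-module $L^2(G,C)$ with the left action
\[
(c\xi)(s)=\sigma_s\big(h(\sigma_s^{-1}(c))\big)\xi(s).
\]
This left action is equivariant and non-degenerate, and
\begin{equation}\label{eq:psi}
\ip{\E_1}{c\,\E_1}\subseteq J\iff c\in\Psi(J).
\end{equation}
Here ``$\Leftarrow$'' follows from the equivariance of $\Psi$, and ``$\Rightarrow$'' follows by using vectors concentrated near the unit of $G$. In particular, $\E=\E_1\otimes\ell^2$ is an $X$-correspondence from $C$ to $C$.

Let $\T$ be the Toeplitz--Pimsner algebra of $\E$, with the induced $G$-action, and let $\T(U)$ be the ideal generated by $C(U)$. The algebra $\T$ is nuclear \cite[Theorem 4.6.25]{BO08}, and its action is amenable because $\sigma$ is \cite[Theorem 6.1]{OS21}.

We claim that $\T$ is tight. By universality, $\T/\T(U)$ is the Toeplitz--Pimsner algebra of the correspondence $\E/\E C(U)$ over $C/C(U)$. In particular, $\T(U)\cap C=C(U)$. By \eqref{eq:psi}, this quotient correspondence is an infinite multiple of one with injective left action. The uniqueness theorem of Fowler and Raeburn \cite[Theorem 3.1]{FR99} therefore shows that a representation of $\T/\T(U)$ is faithful as soon as it is faithful on $C/C(U)$.

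Now let $J$ be an ideal of $\T$, and put $J_0=J\cap C$. The Toeplitz relations give $\ip{\E}{J_0\E}\subseteq J_0$. By \eqref{eq:psi}, we have $J_0=\Psi(J_0)=C(U)$ for some $U$. The previous paragraph then gives $J=\T(U)$, which proves the claim.

The inclusion $C\to\T$ is a $KK^G$-equivalence by Pimsner's theorem \cite[Theorem 4.4 and Remark 4.10]{Pim97}. The inverse and the homotopy in Pimsner's proof are given by representations of $\T$ on the Fock module of $\E$ and on its tensor product with $\T$. In each of them, $C$ acts by the canonical left action or by a direct summand of it. A representation of $\T$ satisfies \eqref{eq:X} as soon as its restriction to $C$ does, because the elements whose matrix coefficients lie in a given ideal form an ideal. So these cycles are $X$-correspondences, and $C\to\T$ is a $KK^G(X)$-equivalence.

Finally, by \cite[Proposition 3.8 and Corollary 3.12]{GS24} there is an isometrically shift-absorbing action $\delta$ on $\Oinf$ that is $KK^G$-equivalent to $\mathbb{C}$. The tensor product of $\T$ with $(\Oinf,\delta)$ and with the trivial action on $\Oinf\otimes\K$ has all the required properties.
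\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range}]
The map is well defined because tight $X$-algebras are continuous and cocycle conjugacies over $X$ have invertible classes. It is injective by Theorem \ref{thm:main}(i), and surjective by Theorem \ref{thm:model}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lie}]
Both actions are amenable because $G$ is. Since $\alpha^\sharp=\beta^\sharp$, both $(A,\alpha)$ and $(A,\beta)$ are tight over the same $G$-space $X=\Prim(A)$.

Let $Z$ be the cotangent bundle of $G/L$. Kasparov's $\gamma$-element equals $1$ for connected, amenable Lie groups \cite[Section 5]{Kas88}. Together with the Thom isomorphism, this shows that $C_0(Z)$ is $KK^G$-equivalent to $\mathbb{C}$.

For $z\in Z$ lying over $gL$, put $\vartheta_z=\beta_g\circ\alpha_g^{-1}$. This is well defined because $\alpha|_L=\beta|_L$. The automorphism $\vartheta_z$ depends continuously on $z$, fixes every ideal of $A$, and satisfies $\vartheta_{gz}\circ\alpha_g=\beta_g\circ\vartheta_z$. Applying $\vartheta$ pointwise therefore gives an isomorphism of $X$-algebras
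\[
(A,\alpha)\otimes C_0(Z)\cong(A,\beta)\otimes C_0(Z).
\]
By Remark \ref{rem:product}, $(A,\alpha)$ and $(A,\beta)$ are $KK^G(X)$-equivalent, and Theorem \ref{thm:main}(i) applies.
\end{proof}

\end{document}
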